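\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\Vol{{\mathrm{Vol}}}
\def\Var{{\mathrm{Var}}}
\def\Net{{\mathcal N}}
\def\Lines{{\mathcal L}}
\def\one{{\mathbf 1}}

\title{Randomized coverings, $\varepsilon$-nets for lines, and planks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Using a model of covering by independently chosen sets, we construct planar sets whose $\varepsilon$-nets for lines must have
$c\,\varepsilon^{-1}\log(1/\varepsilon)$ points. This matches the upper bound of D.~Haussler and E.~Welzl and answers a question of N.~Alon.
The same approach gives the critical exponent for the widths of planks that guarantee a translative covering of $\R^d$, $d\geq3$.
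\end{abstract}

\section{Introduction}

Given a finite set $P\subset\R^2$ and $\varepsilon\in(0,1/2]$, a subset $A\subset P$ is an {\it $\varepsilon$-net for lines}
if it meets every line containing at least $\varepsilon|P|$ points of $P$.
Let $f(\varepsilon)$ be the least number such that every finite planar set has such a net with at most $f(\varepsilon)$ points.

By taking a random sample, D.~Haussler and E.~Welzl \cite{HW} proved that
\begin{equation}\label{eq: HW}
f(\varepsilon)\leq \frac{C}{\varepsilon}\log\frac1\varepsilon,
\end{equation}
and their bound holds for all set systems of bounded VC-dimension.
J.~Matou\v sek, R.~Seidel and E.~Welzl \cite{MSW} asked whether the logarithm can be removed in simple geometric situations.
J.~Pach and G.~Tardos \cite{PT} showed that it is needed for half-spaces in $\R^4$.
For lines, N.~Alon \cite{A} proved that $\varepsilon f(\varepsilon)$ is unbounded, and suggested that \eqref{eq: HW} may be sharp.
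J.~Balogh and J.~Solymosi \cite{BSo} obtained the lower bound $\varepsilon^{-1}(\log\frac1\varepsilon)^{1/3-o(1)}$.
The best bound known to us, $\varepsilon^{-1}(\log\frac1\varepsilon)^{1/2-o(1)}$, is due to J.~Balogh and W.~Samotij \cite{BSa}.

Our setting resembles the randomized model of G.~Livshyts and K.~Tikhomirov \cite{LT}, who cover a convex body by independently placed homothets.
There, a fixed point stays uncovered with probability exponentially small in the total volume of the pieces,
and a union bound over a metric net completes the covering.
We also use independent pieces and a union bound, but place the metric net in a space of weight functions.
This yields a converse: no selection from the random pieces covers much better than independent placement does.

\begin{prop}\label{main}
Let $\eta:=1/200$ and let $n$ be a sufficiently large integer. Let $\Lines$ be a family of $m$ subsets of a set $X$ with $|X|\leq 2m$.
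Assume that each member of $\Lines$ has $n$ points, each point lies in at most $n$ members, and any two points lie in at most one common member.
Let $P$ contain each point of $X$ independently with probability $n^{\eta-1}$.
Then with probability at least $1-3n^{-\eta}$, every $A\subset P$ satisfies
$$\frac1m\bigl|\{\ell\in\Lines:\ \ell\cap A=\emptyset\}\bigr|\geq \exp\Bigl(-\frac{3n|A|}{m}\Bigr)-n^{-\eta}.$$
\end{prop}

Applied to a grid, this determines the order of $f(\varepsilon)$.

\begin{cor}\label{nets}
For all sufficiently small $\varepsilon>0$ we have $f(\varepsilon)\geq 10^{-4}\,\varepsilon^{-1}\log(1/\varepsilon)$.
Thus \eqref{eq: HW} is sharp up to the constant.
\end{cor}

Random subsets of grids were already used in \cite{BSo,BSa}, together with hypergraph containers \cite{BMS,ST}.
From that method we borrow the idea of locating a set by means of a smaller ``fingerprint''.
Our fingerprint is a random half of the set, and only the parities of its intersections with lines are used.

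\bigskip

Our approach also applies to planks. A {\it plank} of width $w$ in $\R^d$ is the closed region between two parallel hyperplanes at distance $w$.
Call a sequence $w_1\geq w_2\geq\dots>0$ {\it universal} in $\R^d$ if any planks of these widths, whatever their normals, have translates that cover $\R^d$.
E.~Makai and J.~Pach \cite{MP} proved that in the plane this is equivalent to $\sum w_i=\infty$, and conjectured the same for all $d$.
H.~Groemer \cite{G} showed that $\sum w_i^{(d+1)/2}=\infty$ is sufficient, and A.~Kupavskii and J.~Pach \cite{KP} that so is
\begin{equation}\label{eq: KP}
\limsup_{n\to\infty}\frac{w_1+\dots+w_n}{\log(1/w_n)}>0;
\end{equation}
see also \cite{KP2}. The threshold turns out to lie strictly between $\sum w_i=\infty$ and \eqref{eq: KP}, and to depend on the dimension.

\begin{theor}\label{planks}
Let $d\geq 3$, let $w_1\geq w_2\geq\dots>0$, and put $b_k:=2^{-k}\sum_{i\leq 2^{2^k}}w_i$.
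\begin{itemize}
\item[(a)] If $\sum_k b_k^d=\infty$, then $(w_i)$ is universal in $\R^d$.
\item[(b)] If $\sum_k b_k^s<\infty$ for some $s\in(0,d)$, and the normals are independent and uniform on the sphere,
then almost surely no translates of the planks cover $\R^d$.
\end{itemize}
\end{theor}

For example, let $\gamma>0$ and $w_i=i^{-1}(\log\log i)^{-\gamma}$ for large $i$. Then $\sum w_i=\infty$, condition \eqref{eq: KP} fails, and $b_k$ is of order $k^{-\gamma}$.
So this sequence is universal in $\R^d$ exactly when $\gamma\leq 1/d$.
We do not decide the borderline case in which $\sum b_k^s$ converges for $s=d$ but for no smaller $s$.

Proposition~\ref{main} and Corollary~\ref{nets} are proved in Sections~\ref{s: main} and~\ref{s: cor}; from the preliminaries they need only Lemma~\ref{sampling}.
Theorem~\ref{planks} is proved in Section~\ref{s: planks}.

\section{Notation and preliminaries}

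Given measurable subsets $S_j$ of a probability space and a finite set $A$ of indices, let $D_A:=\sum_{j\in A}\one_{S_j}$.
The set left uncovered by $A$ is $U_A:=\{D_A=0\}$.
A {\it $p$-random subset} contains each element independently with probability $p$.
The first lemma recovers $U_B$ from a random part of $B$.

\begin{lemma}\label{sampling}
Let $g:\{0,1,\dots\}\to[-M,M]$ satisfy $|\E\, g(\mathrm{Bin}(j,p))-\one_{j=0}|\leq\delta$ for all $j\geq0$.
Let $T$ be a $p$-random subset of $B$, let $\varphi$ be integrable, and put $V:=\int\varphi\, g(D_T)$. Then
$$\Bigl|\E V-\int_{U_B}\varphi\Bigr|\leq\delta\|\varphi\|_1,\qquad \Var\, V\leq M^2\sum_{j\in B}\Bigl(\int_{S_j}|\varphi|\Bigr)^2.$$
For $p=1/2$ one can take $g(j)=(-1)^j$, $M=1$ and $\delta=0$.
\end{lemma}
\begin{proof}
At each point, $D_T$ has distribution $\mathrm{Bin}(D_B,p)$, which gives the first bound.
Changing whether $j\in T$ changes $V$ by at most $c_j:=2M\int_{S_j}|\varphi|$.
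The Efron--Stein inequality \cite[Corollary~3.2]{BLM} gives $\Var\, V\leq\frac14\sum c_j^2$.
\end{proof}

For planks we need small $p$. Suitable functions $g$ come from the theory of population recovery \cite{MS};
we use the one of Y.~Polyanskiy, A.~T.~Suresh and Y.~Wu \cite{PSW}.

\begin{lemma}\label{estimator}
For $p\in(0,1)$ and $\lambda>0$ there is $g$ as in Lemma~\ref{sampling} with $M=e^{\lambda/p}$ and $\delta=e^{-\lambda/2}/p$.
\end{lemma}
\begin{proof}
Let $L$ be Poisson with mean $\lambda$, and $g(i):=(1-1/p)^i\,\Prob\{L\geq i\}$. Then $g(0)=1$ and $|g|\leq\E p^{-L}\leq e^{\lambda/p}$. For $j\geq1$,
$$\E\, g(\mathrm{Bin}(j,p))=(1-p)^j\,\E\sum_{i\leq L}(-1)^i\binom ji=(1-p)^j\,\E(-1)^L\binom{j-1}{L}.$$
The last expectation is the coefficient of $z^{j-1}$ in $e^{-\lambda/(1-z)}/(1-z)$.
On the circle $|z|=1-p$ this function has modulus at most $e^{-\lambda/2}/p$, and Cauchy's estimate finishes the proof.
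\end{proof}

Next, let $d\geq3$, let $I:=[0,1]^d$, and let $\sigma$ be the uniform probability measure on the unit sphere.
For $r=2^{-j}$, the operator $\Pi_r$ averages a function over each dyadic subcube of $I$ of side $r$.
For a bounded function $h$ supported in $I$, let $h^*(u)$ be the supremum of $|\int_S h|/\mathrm{width}(S)$ over planks $S$ with normal $u$.
A plank of width $w$ occupies at most a fraction $\sqrt d\,w/r$ of a dyadic cube of side $r$; in particular, $h^*\leq\sqrt d\,\|h\|_\infty$.
The following is a variant of estimates of D.~Oberlin and E.~Stein \cite{OS} for the Radon transform.

\begin{lemma}\label{radon}
{\rm(i)} If $\Pi_rh=0$, then $\|h^*\|_{L^2(\sigma)}\leq C_d\,r^{1/5}\|h\|_\infty$.

{\rm(ii)} Let $2<s<s'\leq d$. If $h\geq0$ and $\int_Qh\leq t^{s'}$ for every dyadic cube $Q\subset I$, where $t$ is the side of $Q$,
then $\|h^*\|_{L^2(\sigma)}\leq C_{d,s,s'}(\int h)^{1-1/s}$.
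\end{lemma}
\begin{proof}
Fourier inversion on the line gives $h^*(u)\leq\int_\R|\hat h(\xi u)|\,d\xi$.
Split this integral at $|\xi|=\rho$ and apply the Cauchy--Schwarz inequality to the outer part. In polar coordinates we get, for $2<\alpha\leq d$,
$$\|h^*\|_{L^2(\sigma)}\leq 2\rho\sup_{|y|\leq\rho}|\hat h(y)|+C\rho^{1-\alpha/2}\Bigl(\int_{\R^d}|\hat h(y)|^2|y|^{\alpha-d}\,dy\Bigr)^{1/2}.$$
In (i) we have $|\hat h(y)|\leq Cr|y|\,\|h\|_\infty$; take $\alpha=d$ and $\rho=r^{-2/5}$.
In (ii) take $\alpha=s$ and $\rho=(\int h)^{-1/s}$. The last integral is then a constant multiple of $\iint h(x)h(y)|x-y|^{-s}\,dx\,dy$ \cite[Theorem~3.10]{Ma}.
This is at most $C\int h$, because $\int h(y)|x-y|^{-s}\,dy\leq C\sum_{j\geq0}2^{j(s-s')}$.
\end{proof}

\section{Proof of Proposition~\ref{main}}\label{s: main}

We integrate with respect to the uniform probability measure $\mu$ on $\Lines$. Put
$$w:=n/m,\qquad \tau:=n^{-\eta},\qquad q:=n^{\eta-1},\qquad \beta:=n^{20\eta-1}.$$
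For $x\in X$ let $S_x:=\{\ell\in\Lines:\,x\in\ell\}$. Then $\mu(S_x)\leq w$ and $\mu(S_x\cap S_y)\leq1/m$ for $x\neq y$, and $D_A(\ell)=|A\cap\ell|$.
Counting incidences gives $|X|\geq m$, and counting pairs of points gives $1/w\geq(n-1)/4$.
To each $\psi:X\to[0,\beta]$ we attach the weight
$$\varphi_\psi(\ell):=\exp\Bigl(-\sum_{x\in\ell}\psi(x)\Bigr).$$

\begin{lemma}\label{net}
There is a set $\Net$ of functions $\Lines\to[0,1]$, with $\log|\Net|\leq mn^{-1.1}$,
such that every $\varphi_\psi$ is within $n^{-20\eta}$ of an element of $\Net$ in $L^2(\mu)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the $m\times|X|$ incidence matrix, so that $\varphi_\psi=e^{-\Gamma\psi}$.
The diagonal entries of $\Gamma^T\Gamma$ are at most $n$. The other entries are $0$ or $1$, with at most $n^2$ ones in each row.
Hence $\mathrm{tr}\,(\Gamma^T\Gamma)^2\leq4mn^2$, and the number $R$ of singular values of $\Gamma$ exceeding $\theta:=n^{1-40\eta}/3$ satisfies
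$$R\leq 4mn^2\theta^{-4}=324\,mn^{-1.2}.$$
Let $E$ be the span of the corresponding left singular vectors. The Euclidean norm of $\psi$ is at most $\beta\sqrt{2m}$.
So the component of $\Gamma\psi$ orthogonal to $E$ has $L^2(\mu)$-norm at most $\sqrt2\,\theta\beta\leq n^{-20\eta}/2$.
The component in $E$ has norm at most $n\beta=n^{20\eta}$.
The ball of this radius in $E$ has a metric net of mesh $n^{-20\eta}/2$ and size at most $(1+4n^{40\eta})^R\leq n^R$.
Apply the $1$-Lipschitz map $t\mapsto e^{-\max(t,0)}$ to the values of its elements.
\end{proof}

\textbf{Step 1: the union bound.}
For $T\subset X$ and $\varphi\in\Net$ define
$$Y_{T,\varphi}(x):=\frac1w\int_{S_x}\varphi\,(-1)^{D_T},\qquad x\in X.$$
Let $K:=\lfloor mn^{-18\eta}\rfloor$. Let $\mathcal C(T,\varphi)$ consist of the $K$ points where $Y_{T,\varphi}$ is largest, with ties broken by a fixed order.
This set does not depend on $P$. Call $(T,\varphi,J)$ an {\it $s$-certificate} if
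$$|T|\leq s,\qquad J\subset\mathcal C(T,\varphi)\setminus T,\qquad |J|=\lceil s/4\rceil,\qquad T\cup J\subset P.$$
For an integer $s>\tau/w$ we have $|\Net|\leq e^s$, $q|X|\leq 2n^{2\eta}s$ and $qK\leq n^{-16\eta}s$.
So the expected number of $s$-certificates is at most
$$|\Net|\sum_{t\leq s}\frac{(q|X|)^t}{t!}\cdot\frac{(qK)^{\lceil s/4\rceil}}{\lceil s/4\rceil!}
\leq e^s\,(2en^{2\eta})^s\,(4en^{-16\eta})^{s/4}\leq n^{-\eta s}.$$
Moreover, $\E\int D_P^2\leq n^\eta+n^{2\eta}$. Thus, with probability at least $1-3n^{-\eta}$,
\begin{equation}\label{eq: event}
\int D_P^2\leq n^{3\eta},\quad\mbox{and there is no $s$-certificate with $s>\tau/w$.}
\end{equation}
From now on we fix such a $P$ and a set $A\subset P$.

\textbf{Step 2: an extremal pair.}
Choose $B\subset A$ and $\psi:X\to[0,\beta]$ minimizing
$$\Psi(B,\psi):=\log\Bigl(\tau+\int_{U_B}\varphi_\psi\Bigr)+3w|B|+w\sum_{x\in X}\psi(x).$$
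Write $s:=|B|$ and $z:=\tau+\int_{U_B}\varphi_\psi$, and put
$$y(x):=\frac1w\int_{S_x\cap U_{B\setminus\{x\}}}\varphi_\psi,\qquad x\in X.$$
Deleting $x\in B$ increases $z$ by $wy(x)$ and cannot decrease $\Psi$. Hence $\log(1+wy(x)/z)\geq3w$, and
\begin{equation}\label{eq: inside}
y(x)\geq 3z\qquad\mbox{for all }x\in B.
\end{equation}
If $\psi(x)<\beta$, then the derivative of $\Psi$ in $\psi(x)$ is non-negative. For $x\notin B$ this derivative is $w-wy(x)/z$, so
\begin{equation}\label{eq: outside}
y(x)\leq z\qquad\mbox{for all }x\notin B\mbox{ with }\psi(x)<\beta.
\end{equation}
Comparison with $\Psi(\emptyset,0)$ gives $3ws+w\sum\psi(x)\leq\log(1+1/\tau)\leq\log n$. Therefore
\begin{equation}\label{eq: few}
s\leq \frac{m\log n}{n}=o(K),\qquad |\{x:\psi(x)=\beta\}|\leq mn^{-20\eta}\log n=o(K).
\end{equation}
Here and below, $o(\cdot)$ refers to $n\to\infty$ and is uniform in all other data.

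\textbf{Step 3: the set $B$ is small.}
Suppose that $s>\tau/w$. We shall find an $s$-certificate, contradicting \eqref{eq: event}.

Take $\varphi\in\Net$ with $\|\varphi-\varphi_\psi\|_2\leq n^{-20\eta}$, and let $e(x):=w^{-1}\int_{S_x}|\varphi-\varphi_\psi|$. Then
$$\sum_{x\in X}e(x)\leq mn^{-20\eta},\qquad
\sum_{x\in B}e(x)\leq\frac{\|D_P\|_2\,n^{-20\eta}}{w}\leq s\,n^{-17\eta}.$$
So $e(x)\geq\tau/2$ holds for only $o(K)$ points of $X$ and $o(s)$ points of $B$.

Let $T$ be a $\frac12$-random subset of $B$, and put
$$V(x):=\frac1w\int_{S_x}\varphi_\psi\,(-1)^{D_{T\setminus\{x\}}}.$$
By Lemma~\ref{sampling}, applied to $B\setminus\{x\}$, we have $\E V(x)=y(x)$ and
$$\Var\,V(x)\leq\frac1{w^2}\sum_{x'\in B\setminus\{x\}}\mu(S_x\cap S_{x'})^2\leq\frac1{nw}\int_{S_x}D_B.$$
Summing over $x$, and using \eqref{eq: event} for the second sum, we get
$$\sum_{x\in X}\Var\,V(x)\leq\frac1w\int D_B\leq s,\qquad
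\sum_{x\in B}\Var\,V(x)\leq\frac1{nw}\int D_B^2\leq s\,n^{4\eta-1}.$$
By Chebyshev's inequality, the expected number of points with $|V(x)-y(x)|\geq\tau/2$ is at most $4sn^{2\eta}=o(K)$ in $X$,
and at most $4sn^{6\eta-1}=o(s)$ in $B$.
Also, $|B\setminus T|\geq0.4s$ with probability $1-o(1)$.
For $x\notin T$ we have $|Y_{T,\varphi}(x)-V(x)|\leq e(x)$.
We can therefore fix $T$ such that $|B\setminus T|\geq 0.4s$ and
$$|Y_{T,\varphi}(x)-y(x)|<\tau\leq z$$
for all but $o(K)$ points of $X\setminus T$ and all but $o(s)$ points of $B\setminus T$.

By \eqref{eq: outside} and \eqref{eq: few}, only $o(K)$ points of $X$ satisfy $Y_{T,\varphi}(x)>2z$. All of them thus belong to $\mathcal C(T,\varphi)$.
By \eqref{eq: inside}, they include at least $\lceil s/4\rceil$ points of $B\setminus T$. This is the required certificate.

\textbf{Step 4: conclusion.}
We now know that $1-\mu(U_B)\leq ws\leq\tau$. By Jensen's inequality,
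$$z\geq\int\varphi_\psi\geq\exp\Bigl(-w\sum_{x\in X}\psi(x)\Bigr).$$
Hence $\Psi(A,0)\geq\Psi(B,\psi)\geq0$. This says that $\mu(U_A)+\tau\geq e^{-3w|A|}$, which proves the proposition.

\section{Proof of Corollary~\ref{nets}}\label{s: cor}

We use G.~Elekes' grid from incidence geometry. Let $n:=\lfloor(8\varepsilon)^{-1/2}\rfloor$ and $X:=\{1,\dots,n\}\times\{1,\dots,2n^2\}$.
Let $\Lines$ consist of the traces on $X$ of the $m=n^3$ lines
$$y=ax+b,\qquad a\in\{1,\dots,n\},\quad b\in\{1,\dots,n^2\}.$$
Each has $n$ points, and each point lies on at most one line of each slope. So Proposition~\ref{main} applies.
By Chernoff's inequality, with probability $1-o(1)$ we have $|P|\leq4n^{2+\eta}$, and all $n^3$ lines contain at least $n^\eta/2$ points of $P$.
Fix a set $P$ with these properties for which the proposition holds.

Each line of $\Lines$ contains at least $|P|/(8n^2)\geq\varepsilon|P|$ points of $P$, so an $\varepsilon$-net $A$ meets them all.
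Then $\exp(-3|A|/n^2)\leq n^{-\eta}$, that is,
$$|A|\geq\frac{n^2\log n}{600}=\frac{1-o(1)}{9600}\cdot\frac1\varepsilon\log\frac1\varepsilon.$$

\section{Proof of Theorem~\ref{planks}}\label{s: planks}

\subsection{Proof of part (a)}

As in \cite{LT}, we cover small bodies by groups of pieces of different sizes, and then assemble these bodies.

First, at most $n$ planks ($n\geq2$) of total width $W\geq40d\log n$ have translates covering the unit ball; compare \cite[Theorem~2]{KP}.
Indeed, we may assume that all widths are below $2$, and we discard those below $1/n$.
Give the planks independent offsets, uniform in $[-2,2]$.
Take a metric net in the ball of mesh $1/(4n)$ and size at most $(9n)^d$.
A net point lies in the middle half of the $i$-th plank with probability $w_i/8$, and then the plank contains its $1/(4n)$-neighbourhood.
So the covering fails with probability at most $(9n)^de^{-(W-1)/8}<1$.

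Let $e_k$ be $2^{-k}$ times the total width of the planks with $2^{2^{k-1}}<i\leq2^{2^k}$.
By scaling, this group covers a ball of radius $e_k/(40d)$, and hence a cube of side $c_de_k$ parallel to the axes.
Since $b_k=O(2^{-k})+\sum_{j\leq k}2^{j-k}e_j$, Young's inequality gives $\sum e_k^d=\infty$.
By a theorem of A.~Meir and L.~Moser \cite{MM}, parallel cubes of total volume more than $2^d-1$ have translates covering the unit cube.
Our cubes split into infinitely many such families, and so they cover $\R^d$.

\subsection{A single scale}

Let $u_i$ be the random normals, and let $S_i:=\{x\in I:\,|\langle x,u_i\rangle-t_i|\leq w_i/2\}$, where the offsets $t_i$ are arbitrary.
Constants $C$ depend only on $d$ and $s$. Put
$$a:=\frac1{4d},\qquad\kappa:=10^{-5}a^2.$$
For a large real number $N$, let $r=r(N)$ be the largest number $2^{-j}$ not exceeding $N^{-a}$.
A {\it step function} is a function constant on the dyadic cubes of side $r$; there are at most $2^dN^{1/4}$ such cubes in $I$.
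Write $\pi_i:=\Pi_r\one_{S_i}$ and $f_A:=\Pi_r\one_{U_A}$. Call $i$ {\it narrow} if $N^{1-3\kappa}<i\leq N$.
The next lemma says that, however the planks are placed, the thinnest ones act locally like independently placed pieces.

\begin{lemma}\label{one scale}
Suppose that $w_i\leq i^{\kappa/4-1}$ for $i\leq N$. With probability at least $1-CN^{-\kappa}$ the following hold.

{\rm(A)} For all offsets and every $A\subset\{i\leq N\}$ there is $A'\subset A\cap\{i\leq N^{1-\kappa}\}$ such that $A\setminus A'$ consists of narrow indices and
$$\|f_A-e^{-\Lambda}f_{A'}\|_1\leq N^{-\kappa/2},\qquad\mbox{where }\Lambda:=\sum_{i\in A\setminus A'}\pi_i.$$

{\rm(B)} Every step function $\psi:I\to[0,1]$ satisfies
$$\sum_{i\ \mathrm{narrow}}w_i\psi^*(u_i)\leq\Bigl(\sum_{i\leq N}w_i\Bigr)\int\psi^*\,d\sigma+N^{-1/4}.$$
\end{lemma}
\begin{proof}
Narrow planks have width at most $w:=N^{4\kappa-1}$.

In (B), rounding the values of $\psi$ down to $N^{-1}\Z$ changes both sides by $O(N^{\kappa/4-1})$, and leaves at most $(N+1)^{2^dN^{1/4}}$ functions.
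For each of them, Hoeffding's inequality shows that the left side exceeds its mean by $N^{-1/4}/2$ with probability at most $\exp(-N^{1/2-8\kappa}/(2d))$.
The union bound gives (B).

In (A) we may assume that $t_i\in N^{-2}\Z$ and $|t_i|\leq d+1$, at the cost of an error $O(1/N)$.
Each offset then has fewer than $N^3-1$ possible values. Put $t:=N^{-1-2\kappa}$.

\textbf{Claim.} {\it With probability at least $1-CN^{-\kappa}$ the following holds for all such offsets,
all sets $F\subset\{i\leq N\}$ with at least $N^{1-2\kappa}$ narrow members, and all step functions $\varphi$ with values in $[-1,1]\cap N^{-1}\Z$.
Some narrow $i\in F$ has $|y_i|\leq t$, where}
$$y_i:=\int_{S_i}\varphi\,(\one_{U_{F\setminus\{i\}}}-f_F).$$

Let $\theta_{ij}$ be the sine of the angle between $u_i$ and $u_j$. Since $d\geq3$, we have $\E\theta_{ij}^{-3/2}<\infty$.
So with probability at least $1-CN^{-\kappa}$ we have $\sum_{i\neq j\leq N}\theta_{ij}^{-3/2}\leq N^{2+\kappa}$; assume this.
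For narrow $i\neq j$,
$$\Vol(S_i\cap S_j)\leq Cw\min(1,w/\theta_{ij})\leq Cw^{7/4}\theta_{ij}^{-3/4},\qquad\int_{S_j}\pi_i\leq dw^2/r.$$

Suppose the Claim fails for $F$ and $\varphi$. Let $B$ be the set of narrow members of $F$, let $m:=|B|$, and let $W:=F\setminus B$.
Take $g$ from Lemma~\ref{estimator} with $p:=a/200$ and $\lambda:=(a^2/4000)\log N$. Then $M=N^{a/20}$ and $\delta w=o(t)$.
For a $p$-random $T\subset B$ put
$$H_T:=\one_{U_W}\,g(D_T),\qquad V_i:=\int_{S_i}\varphi H_{T\setminus\{i\}}-\int\varphi\pi_iH_T\quad(i\in B).$$
Lemma~\ref{sampling}, applied to each of the two integrals, gives $\E V_i=y_i+o(t)$ and
$$\sum_{i\in B}\Var\,V_i\leq CM^2\bigl(w^{7/2}N^{2+\kappa}+N^2w^4r^{-2}\bigr)\leq N^{-1.4}.$$
Since $N^{-1.4}t^{-2}=o(m)$, the inequalities of Chebyshev and Markov provide $T$ with $|T|\leq3pm$,
and $J\subset B\setminus T$ with $|J|=\lceil m/2\rceil$, such that $|V_i|\geq t/2$ on $J$.
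For $i\notin T$ we have $V_i=\int_{S_i}G$, where $G:=\varphi\,(H_T-\Pi_rH_T)$. Thus
\begin{equation}\label{eq: exceptional}
G^*(u_i)\geq t/(2w)=N^{-6\kappa}/2\qquad\mbox{for all }i\in J.
\end{equation}

Now fix $m$, $\varphi$, $J$, and the sets $W,T$ with their offsets.
The function $G$ depends only on the normals indexed by $W\cup T$, and satisfies $\Pi_rG=0$ and $|G|\leq2M$.
By Lemma~\ref{radon}(i), the directions with $G^*\geq N^{-6\kappa}/2$ have measure at most $Cr^{2/5}M^2N^{12\kappa}\leq N^{-a/4}$.
So \eqref{eq: exceptional} has probability at most $N^{-a|J|/4}$.
There are $N^{o(m)}$ choices of $\varphi$ and of $W$ with offsets, at most $N^{12pm}$ choices of $T$ with offsets,
and at most $(eN/|J|)^{|J|}\leq N^{3\kappa|J|}$ choices of $J$.
The total probability is at most $N^{-am/20}$. Summing over $m\geq N^{1-2\kappa}$ proves the Claim.

To deduce (A), start with $F=A$ and delete indices one at a time. Put $\Lambda_F:=\sum_{i\in A\setminus F}\pi_i$ and $v_F:=e^{-\Lambda_F}f_F$, so that $v_A=f_A$.
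For $i\in F$ we have $f_{F\setminus\{i\}}=f_F+q_i$, where $q_i:=\Pi_r\one_{S_i\cap U_{F\setminus\{i\}}}$ and $0\leq q_i\leq\pi_i$. Hence, pointwise,
\begin{equation}\label{eq: step}
|v_{F\setminus\{i\}}-v_F|\leq\pi_i,\qquad
\bigl|v_{F\setminus\{i\}}-v_F-e^{-\Lambda_F}(q_i-\pi_if_F)\bigr|\leq\pi_i^2.
\end{equation}
While $F$ has at least $N^{1-2\kappa}$ narrow members, let $\varphi_0:=(v_F-f_A)e^{-\Lambda_F}$.
Round it towards zero to a function $\varphi$ with values in $N^{-1}\Z$, and delete the index $i$ given by the Claim.
Then $|\int\varphi_0(q_i-\pi_if_F)|\leq|y_i|+\sqrt d\,w/N\leq2t$. By \eqref{eq: step},
$$\|v_{F\setminus\{i\}}-f_A\|_2^2\leq\|v_F-f_A\|_2^2+4t+3\int\pi_i^2\leq\|v_F-f_A\|_2^2+5t.$$
When this process stops, $\|v_F-f_A\|_1\leq\sqrt{5Nt}=\sqrt5\,N^{-\kappa}$.
Finally, delete the remaining indices exceeding $N^{1-\kappa}$.
There are fewer than $N^{1-2\kappa}$ of them, each of width at most $N^{5\kappa/4-1}$.
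By \eqref{eq: step}, this changes $v_F$ by at most $\sqrt d\,N^{-3\kappa/4}$ in $L^1$. The set that remains is $A'$.
\end{proof}

\subsection{Proof of part (b)}

We may assume that $2<s<d$. Put
$$N_k:=\exp\bigl((1-\kappa)^{-k}\bigr),\qquad r_k:=r(N_k),\qquad\beta_k:=\frac1{\log N_k}\sum_{i\leq N_k}w_i.$$
If $2^{2^{j-1}}<N_k\leq2^{2^j}$, then $\beta_k\leq3b_j$, and each $j$ occurs for boundedly many $k$. So $\sum\beta_k^s<\infty$.
Since $(b_k)$ is bounded, we also have $w_i=O(i^{-1}\log(i+1))$.

Fix a large $k_0$. If the planks can cover $\R^d$, then by scaling and compactness, for any $R\geq2$,
finitely many planks with the same normals and widths $2w_i/R$ can cover $I$.
Replace $w_i$ by $2w_i/R$, keeping the numbers $\beta_k$ as upper bounds. Choose $R$ so large that now
$$w_i\leq i^{\kappa/4-1}\ \mbox{ for all }i,\qquad\sqrt d\sum_{i\leq N_{k_0}}w_i\leq\frac14.$$
With probability at least $1-C\sum_{k>k_0}N_k^{-\kappa}$, Lemma~\ref{one scale} holds for all $N=N_k$ with $k>k_0$.
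We show that on this event no finite subfamily covers $I$. Letting $k_0\to\infty$ then proves (b).

Fix the offsets and $L>k_0$. Let $A_L:=\{i\leq N_L\}$, and for $k=L,\dots,k_0+1$ let $A_{k-1}:=A_k'$, as given by (A) with $N=N_k$.
Denote the corresponding function $\Lambda$ by $\Lambda_k$, and write $U_k:=U_{A_k}$. Then $U_k\subset U_{k-1}$ and $\Vol(U_{k_0})\geq3/4$.

We move mass onto $U_L$ by local renormalization, in the spirit of the distortion method of \cite{BBMST}.
Put $\zeta:=\min\{\kappa^2/10,\ \kappa a(d-s)/2\}$ and $h_{k_0}:=\one_{U_{k_0}}$.
Call a dyadic cube $Q$ of side $r_k$ {\it good} if $\Vol(U_k\cap Q)>N_k^{-\zeta}\Vol(U_{k-1}\cap Q)$, and {\it bad} otherwise. Define
$$h_k:=h_{k-1}\one_{U_k}\frac{\Vol(U_{k-1}\cap Q)}{\Vol(U_k\cap Q)}\ \mbox{ on good cubes }Q,\qquad h_k:=0\ \mbox{ on bad ones}.$$
By induction, $h_k$ vanishes off $U_k$ and is constant on each set $U_k\cap Q$. Consequently $\int_Qh_k=\int_Qh_{k-1}$ on good cubes. Also,
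$$h_k\leq\prod_{k_0<j\leq k}N_j^{\zeta}\leq N_k^{\zeta/\kappa}.$$
We estimate the mass lost at step $k$, distinguishing two kinds of bad cubes.

\textbf{Case 1:} $\Lambda_k\leq\frac\zeta2\log N_k$ on the cube. There
$$e^{-\Lambda_k}\Pi_{r_k}\one_{U_{k-1}}-\Pi_{r_k}\one_{U_k}\geq\tfrac12N_k^{-\zeta/2}\,\Pi_{r_k}\one_{U_{k-1}}.$$
By (A), these cubes together contain a part of $U_{k-1}$ of volume at most $2N_k^{(\zeta-\kappa)/2}$.
The integral of $h_{k-1}$ over them is therefore at most $N_k^{-\kappa/4}$.

\textbf{Case 2:} $\Lambda_k>\frac\zeta2\log N_k$ on the cube.
Let $\psi$ equal $\Pi_{r_k}h_{k-1}$ on these cubes and $0$ elsewhere, so that the lost mass is $\nu:=\int\psi$.
We check that every dyadic cube $Q$ of side $t$ satisfies
\begin{equation}\label{eq: frostman}
\int_Q\psi\leq t^{d-\zeta/(\kappa a)}\leq t^{(d+s)/2}.
\end{equation}
For $t<r_k$ this follows from $\psi\leq N_k^{\zeta/\kappa}$ and $t\leq N_k^{-a}$.
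Otherwise, let $j>k_0$ be the least index with $r_j\leq t$. Then $\int_Q\psi\leq\int_Qh_{k-1}\leq\int_Qh_{j-1}$.
Here either $j-1=k_0$ and $h_{j-1}\leq1$, or $t<N_{j-1}^{-a}$ and $h_{j-1}\leq t^{-\zeta/(\kappa a)}$. This proves \eqref{eq: frostman}.

Now apply (B) with $N=N_k$ to $N_k^{-\zeta/\kappa}\psi$, and then Lemma~\ref{radon}(ii):
$$\frac\zeta2\,\nu\log N_k\leq\int\Lambda_k\psi\leq\sum_{i\ \mathrm{narrow}}w_i\psi^*(u_i)
\leq C\beta_k\nu^{1-1/s}\log N_k+N_k^{-1/5}.$$
It follows that $\nu\leq C(\beta_k^s+N_k^{-1/5})$.

Combining the two cases, we obtain
$$\int h_L\geq\frac34-C\sum_{k>k_0}\bigl(N_k^{-\kappa/4}+\beta_k^s\bigr)>0$$
when $k_0$ is large. So $U_L\neq\emptyset$ for every $L$, and the theorem follows.

\end{document}
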